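\documentclass{amsart}

\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage[numbers]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\eps}{\varepsilon}
\newcommand{\heat}{(\partial_t-\Delta)}

\begin{document}

\title[Stable singularities in codimension two]{Stable type II singularities of mean curvature flow in codimension two and finite time blow-up for symplectic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mean curvature flow of surfaces in four-manifolds is shown to have type II singularities which cannot be perturbed away. Every isotopy class of closed embedded surfaces, including that of the round sphere in $\RR^4$, contains an open set of surfaces for which each tangent flow at the first singularity is a union of at least two planes, counted with multiplicity. Thus the analogue of Huisken's genericity conjecture is false in codimension two. The same behaviour occurs for open sets of embedded symplectic surfaces in K\"ahler--Einstein surfaces. In particular, in the symplectic isotopy class of any smooth curve of degree at least two in $\CP^2$, long time existence fails even for generic initial data.
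\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Mean curvature flow moves a submanifold with velocity equal to its mean curvature vector. We consider a closed surface $\Sigma$, a Riemannian four-manifold $(M,g)$ which is either closed or Euclidean, and a family of immersions $F:\ \Sigma\times[0,T)\to M$ satisfying
\begin{align}
\frac{\partial F}{\partial t}&=H,\label{eq:mcf}\\
F(\cdot,0)&=F_0.\notag
\end{align}
We take $T$ to be maximal and write $F_t=F(\cdot,t)$. If $T$ is finite then the second fundamental form $A$ is unbounded, and the points of $M$ near which this happens are called singular. The singularity is of type I if $(T-t)|A|^2$ is bounded, and of type II otherwise. In either case Huisken's monotonicity formula \cite{Hu90} shows that parabolic rescalings about a singular point have self-similar limits, the tangent flows.

For closed curves in the plane, embeddedness leaves the round circle as the only singularity. This is Grayson's theorem \cite{Gr87}. Huisken \cite{Hu98} explained it by a comparison between extrinsic and intrinsic distance, and Andrews and Bryan \cite{AB} sharpened the comparison until it bounds the curvature outright. Curves with loops, on the other hand, can form type II cusps which survive perturbation \cite{An}. For embedded surfaces in $\RR^3$ the counterpart of Grayson's theorem is Huisken's conjecture that generic flows have only spherical and cylindrical singularities. This is now a theorem, through work of Colding and Minicozzi \cite{CM12}, Chodosh, Choi, Mantoulidis and Schulze \cite{CCMS,CCS}, and Bamler and Kleiner \cite{BK}; see also \cite{DHS}. In higher codimension the flow does not preserve embeddedness \cite{Al}, and the hope has been that genericity alone will select a short list of smooth singularity models. Stable self-shrinkers have been studied with this in view \cite{ALW,CM20}, and Sun \cite{Su} has shown that any closed curve can be perturbed, using two extra dimensions, so that it shrinks to a round point.

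The question is of particular interest for symplectic surfaces in a K\"ahler--Einstein surface. These remain symplectic under the flow and have no type I singularities \cite{CT,CL01,Wa}, so the flow has been proposed as a way to deform them to holomorphic curves, and hence to approach the symplectic isotopy problem \cite{HL}. Long time existence is known under graphical, smallness or pinching assumptions \cite{Wa,CLT,HL,HLY}. Singular examples are known in the hyperk\"ahler case, where almost calibrated Lagrangians are symplectic for another K\"ahler form \cite{Ne07,LO}, and Neves \cite{Ne13} found singular flows in every Hamiltonian isotopy class of Lagrangian surfaces in a Calabi--Yau surface. Those results concern Lagrangian initial data, a condition of infinite codimension. To our knowledge it has remained possible that generic symplectic surfaces flow smoothly for all time.

We show here that neither expectation is correct. In Theorem \ref{thm:main} we modify an arbitrary embedded surface, by an isotopy supported in a small ball, so that every nearby surface develops a type II singularity whose tangent flows are all unions of planes. No sphere, cylinder or other curved self-shrinker appears at the first singular time. In Theorem \ref{thm:symp} we obtain the same conclusion for an open set of embedded symplectic surfaces, in any symplectic isotopy class which arises by smoothing a node. The proofs combine two facts which might seem incompatible. A long thin neck must pinch if it is isolated and has something large on each side, as in Grayson's dumbbell \cite{Gr89}; and a symplectic surface cannot pinch like a cylinder. We arrange for the flow itself to produce an isolated symplectic neck, by letting sheets pass through each other during a short initial interval. The idea of inserting a Euclidean model at a small scale is taken from \cite{Ne13}.

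The constructions take place in a single coordinate chart, for which we now fix notation. Points of $\RR^4=\CC^2$ are written $X=(w,y)$, where $w=x+iz$ and $y=y_1+iy_2$. We put $Y=(z,y_1,y_2)$, so that $|Y|$ is the distance from the $x$-axis, and let $B_R$ be the closed ball of radius $R$ about the origin. The standard symplectic form is
$$
\omega_0=dx\wedge dz+dy_1\wedge dy_2.
$$
On an oriented surface in $\CC^2$ with oriented orthonormal frame $e_1,e_2$, the cosine of the K\"ahler angle is $\eta=\omega_0(e_1,e_2)$, and the surface is symplectic when $\eta>0$.

\section{A barrier estimate for thin necks}
\label{sec:neck}

The cylinder $\{|y|=1,\ z=0\}$ has radius $\sqrt{1-2t}$ at time $t$, while the plane $\{y=1\}$ touches it at $t=0$ and does not move. Our first result says that a flow which resembles this configuration at one positive time must lose its neck, whatever happens far away.

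\begin{theorem}
\label{thm:neck}
Let $0<t_0<1/2$, let $c=\sqrt{1-t_0}$, and let $D$ be the three-dimensional ball $\{x=0,\ |Y|\leq c\}$. There are $R$ and $\eps>0$ with the following property. Suppose $F$ is a smooth solution of \eqref{eq:mcf} on $\Sigma\times[t_0,1]$, and $M$ has a chart containing $B_R$ in which $g$ is $\eps$-close in $C^1$ to the Euclidean metric. Suppose also that each point of $F_{t_0}(\Sigma)\cap B_R$ satisfies
\begin{equation}\label{eq:hyp}
|Y|^2\leq 1-2t_0+\eps\qquad\text{or}\qquad y_1\geq 1-\eps .
\end{equation}
Then $F_t(\Sigma)$ is disjoint from $\partial D$ for $t_0\leq t\leq 1$, and $F_1(\Sigma)$ is disjoint from $D$.
\end{theorem}

\begin{proof}
The restriction to the flow of an ambient function $\varphi(X,t)$ satisfies
$$
\heat\varphi=\varphi_t-\operatorname{tr}_{T\Sigma}\operatorname{Hess}\varphi .
$$
We compute with the Euclidean metric. Each contradiction below holds with a positive margin depending only on $t_0$ and $R$, so it persists for $g$ if $\eps$ is chosen small after $R$.

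We first keep the two parts of the surface apart. Choose $d>0$ with $\sqrt{1-2t_0}<c-d$ and $c+d<1$, and define
$$
u=d^2-(y_1-c)^2,\qquad v=\exp\left(\sqrt{1+|X|^2}+Nt-R/2\right),\qquad N=5+5d^{-2}.
$$
Then $|\nabla v|\leq v$, $\heat v\geq (N-3)v$, and $\heat u=2|\nabla y_1|^2$. We claim that $u<v$ on the part of the flow in $B_R$. This holds at time $t_0$, when $u<0$ by \eqref{eq:hyp}, and on $\partial B_R$, where $v>1$. At a first point where $u=v$ we would have $\nabla u=\nabla v$ and $\heat(u-v)\geq0$, so that
$$
2|y_1-c|\,|\nabla y_1|\leq v\qquad\text{and}\qquad 2|\nabla y_1|^2\geq (N-3)v .
$$
If $v\geq d^2/2$ the second inequality gives $|\nabla y_1|^2\geq 5/4$, which is impossible. If $v<d^2/2$ then $(y_1-c)^2=d^2-v>d^2/2$, so the first inequality gives $2|\nabla y_1|^2\leq v^2/d^2\leq v/2$, contradicting the second. This proves the claim. For $R$ large we have $v<d^2$ on $B_{R/4}\times[t_0,1]$, so the surface never meets the hyperplane $\{y_1=c\}$ inside $B_{R/4}$.

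It follows that the part of the flow in $B_{R/4}\cap\{y_1\leq c\}$ has boundary only on $\partial B_{R/4}$. On this part we compare
$$
f=|Y|^2+2t-1-\eps\qquad\text{with}\qquad \tilde v=\exp\left(\sqrt{1+|X|^2}+5t-R/8\right).
$$
These satisfy
$$
\heat f=2-2\left(2-|\nabla x|^2\right)\leq 0,\qquad \heat\tilde v\geq 2\tilde v .
$$
We have $f\leq0$ at time $t_0$ by \eqref{eq:hyp}, and $f<\tilde v$ on $\partial B_{R/4}$ if $R$ is large. The maximum principle gives $f<\tilde v$ for $t_0\leq t\leq1$.

Finally, $D$ lies in $B_1\cap\{y_1\leq c\}$, where $\tilde v<t_0/2$ if $R$ is large. On the other hand $f\geq t_0-\eps$ on $\partial D\times[t_0,1]$, and $f\geq 1-\eps$ on $D\times\{1\}$. So the flow meets neither set.
\end{proof}

\begin{corollary}
\label{cor:neck}
Under the hypotheses of Theorem \ref{thm:neck}, let $\sigma$ be a path in $\Sigma$ whose endpoints are not mapped into $D$ at any time in $[t_0,1]$. Then the mod $2$ intersection number of $F_{t_0}\circ\sigma$ with $D$ is zero.
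\end{corollary}

\begin{proof}
The paths $F_t\circ\sigma$ avoid $\partial D$ and their endpoints avoid $D$, so the intersection number is independent of $t$. It vanishes at $t=1$.
\end{proof}

\section{The K\"ahler angle bound and tangent flows}
\label{sec:angle}

By a \emph{model} we mean a smooth, oriented, properly immersed surface $S$ in $\CC^2$ which, outside a compact set, coincides with a translate of one of the cones $\{w=0\}$ and $\{wy=0\}$, with its complex orientation.

Suppose that a closed immersed surface in $M$ coincides with that cone in a chart centred at $p$, that it is embedded away from $p$, and that $g(p)$ is Euclidean in the chart. For small $\lambda>0$ we replace the cone near $p$ by the appropriate translate of $\lambda S$, and call the result $\Sigma_\lambda$. We then multiply $g$ by $\lambda^{-2}$, and dilate and translate the chart so that the inserted piece is $S$ itself. All lengths and times below refer to this rescaled metric, which converges smoothly to the Euclidean metric on compact subsets of the chart as $\lambda\to0$.

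We say that a statement holds for \emph{flows near $S$} if, for each sufficiently small $\lambda$, it holds for the solutions of \eqref{eq:mcf} starting from all smooth immersions in some $C^2$ neighbourhood of $\Sigma_\lambda$.

To control these flows away from the model we use the pseudolocality theorem of Chen and Yin \cite[Section 7]{CY}; see also \cite{Wh}. It provides a constant $R_0$ with the following property. Call a point of the initial surface \emph{flat} if the metric is smoothly close to Euclidean on the ball of radius $R_0$ about it, and the surface meets this ball in a single disc on which $|A|<R_0^{-2}$. Then
\begin{equation}\label{eq:pseudo}
|A|\leq 1/100\quad\text{within distance $10$ of a flat point, for }0\leq t<\min\{T,1\}.
\end{equation}
In particular the points of the surface near a flat point move by at most $1/50$. Interpolating between this bound and \eqref{eq:pseudo} shows that their tangent planes turn through an angle less than $1/2$.

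We also need the K\"ahler angle for a general metric. Orient the chart by $\omega_0^2$. Complete an oriented orthonormal frame $e_1,e_2$ of the surface to an oriented orthonormal frame of $M$, and let
$$
G=e_1\wedge e_2+e_3\wedge e_4 .
$$
We normalize the inner product on self-dual two-forms so that $|G|=1$. Let $\Omega$ be the self-dual part of $\omega_0$, scaled to have length one, and define $\eta=\langle G,\Omega\rangle$. This agrees with the earlier definition when $g$ is Euclidean.

The next result is a local form of the arguments of Chen and Li \cite{CL01,CL02} and Wang \cite{Wa}.

\begin{theorem}
\label{thm:angle}
Let $S$ be a model, let $B$ be a sufficiently large closed ball about the origin, and let $0<\delta\leq1/2$. The following hold for flows near $S$, at times $t<\min\{T,1\}$.
\begin{enumerate}
\item Outside $B$ we have $|A|\leq 1$, and within distance $1$ of $\partial B$ we have $\eta\geq1/2$.
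\item If $\eta\geq\delta$ in $B$ at time $t_1$, then for $t\geq t_1$ we have, within distance $1$ of $B$,
\begin{equation}\label{eq:angle}
\eta\geq\frac\delta2\qquad\text{and}\qquad \heat\eta\geq\frac\delta8|H|^2-1 .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}
If $B$ is large and $\lambda$ is small, every point of the initial surface which lies outside $B$, or within distance $10$ of $\partial B$, is flat. Near $\partial B$ the model consists of complex lines, on which $\eta=1$. Comparison with shrinking spheres shows that up to time $1$ the flow stays within distance $3$ of the initial surface. The first statement therefore follows from \eqref{eq:pseudo}. It also follows that the part of the flow near $B$ comes from a fixed piece of $S$, and so is oriented.

Let $h^\alpha_{ij}$ be the components of $A$. Differentiating $G$ gives
$$
\nabla_iG=(h^4_{i1}+h^3_{i2})(e_1\wedge e_3+e_4\wedge e_2)+(h^4_{i2}-h^3_{i1})(e_1\wedge e_4+e_2\wedge e_3).
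$$
Since
$$
H^3=(h^4_{21}+h^3_{22})-(h^4_{12}-h^3_{11}),\qquad H^4=(h^4_{11}+h^3_{12})+(h^4_{22}-h^3_{21}),
$$
we have $|H|^2\leq 2|\nabla G|^2$. The time derivative $\nabla_tG$ is given by the same formula as $\nabla_iG$, with $\nabla_jH^\alpha$ in place of $h^\alpha_{ij}$. By the Codazzi equations it equals the component of $\Delta G$ orthogonal to $G$, up to ambient curvature terms. Hence
$$
(\nabla_t-\Delta)G=|\nabla G|^2G+O(|\mathrm{Rm}|).
$$
Along the flow $(\nabla_t-\Delta)\Omega=-\operatorname{tr}_{T\Sigma}\nabla^2\Omega$. The quantities $\mathrm{Rm}$, $\nabla\Omega$ and $\nabla^2\Omega$ all tend to zero near $B$ as $\lambda\to0$, so
$$
\heat\eta\geq\eta|\nabla G|^2-\eps|\nabla G|-\eps,
$$
where $\eps\to0$ with $\lambda$. Wherever $\eta\geq\delta/2$ this gives
$$
\heat\eta\geq\frac\delta4|\nabla G|^2-\frac{\eps^2}{\delta}-\eps .
$$
Choose $\lambda$ so small that $\eps^2/\delta+\eps<\delta/2$. Since $\eta\geq\delta$ at time $t_1$ and on $\partial B$, the maximum principle shows that $\eta$ cannot fall to $\delta/2$ before time $1$. Both parts of \eqref{eq:angle} follow.
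\end{proof}

We say that a flow has \emph{planar singularities} if $T$ is finite, the singularity is of type II, and every tangent flow at every singular point is, for negative times, a static union of planes through the origin with total multiplicity at least two.

\begin{corollary}
\label{cor:planar}
In the situation of Theorem \ref{thm:angle}(2), if $T\leq1$ then the flow has planar singularities.
\end{corollary}

\begin{proof}
Any singular point $X_0$ lies in $B$. Embed $M$ isometrically in a Euclidean space, so that the surface moves by its mean curvature plus a bounded normal term. Let $\rho$ be the two-dimensional backward heat kernel centred at $(X_0,T)$, multiplied by a cutoff function supported near $X_0$. Then $\int\rho$ is bounded, and the weighted monotonicity formula \cite{Hu90,Ec}, applied to the bounded non-negative function $1-\eta$, gives with \eqref{eq:angle}
$$
\frac{d}{dt}\int(1-\eta)\rho\leq C-\frac\delta8\int|H|^2\rho .
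$$
Thus $\int_{t_1}^T\!\int|H|^2\rho$ is finite. This integral is scale invariant, so along any sequence of rescalings about $(X_0,T)$ the mean curvature tends to zero in $L^2$ on compact subsets of $\{t<0\}$. A tangent flow is therefore both stationary and self-similar, which makes it a static minimal cone.

By Ilmanen's theorem \cite{Il}, a tangent flow at the first singular time of a smooth flow of closed immersed surfaces is supported on a properly immersed branched surface, with integer multiplicities. A smooth piece of a two-dimensional minimal cone lies in a plane through the origin, so by analytic continuation each component is such a plane. If the total multiplicity were one, then $X_0$ would be regular by White's theorem \cite{Wh}, which bounds the curvature near any point of Gaussian density close to one.

It remains to exclude a bound $|A|^2\leq C/(T-t)$. Suppose it holds, and choose $q\in\Sigma$ such that $|A|$ is unbounded on every neighbourhood of $q$. Each point moves at most $C'\sqrt{T-t}$ after time $t$, so $F_t$ has a continuous limit $F_T$. The rescalings about $(F_T(q),T)$, based at $q$, subconverge smoothly to a single plane by the above. Hence for any large $K$ there is a time $t_2$ close to $T$ at which the intrinsic disc of radius $K\sqrt{T-t_2}$ about $q$ is almost flat. Its boundary remains at distance at least $\frac K2\sqrt{T-t_2}$ from $F_T(q)$ until time $T$. The monotonicity formula for the evolution of this disc alone shows that its Gaussian density at $(F_T(q),T)$ is close to one. White's theorem now bounds the curvature near $q$, a contradiction.
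\end{proof}

\section{Finite time singularities of the symplectic flow}
\label{sec:symp}

Suppose a closed symplectic surface coincides with $\{wy=0\}$ in a Darboux chart and is embedded elsewhere. Its \emph{smoothing} is obtained by replacing $\{wy=0\}$ with $\{wy=\eps\chi_0\}$, where $\chi_0$ is a cutoff function equal to $1$ near the origin and $\eps$ is small. This is an embedded symplectic surface, and different choices give surfaces which are \emph{symplectically isotopic}, that is, isotopic through embedded symplectic surfaces.

We call an embedded symplectic surface \emph{nodal} if it is symplectically isotopic to such a smoothing. A smooth holomorphic curve which degenerates to a curve with one ordinary double point is nodal. This applies to all smooth curves of degree at least two in $\CP^2$, and to the smooth members of any Lefschetz pencil which has a singular member.

\begin{theorem}
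\label{thm:symp}
Let $M$ be a closed K\"ahler--Einstein surface. The symplectic isotopy class of any nodal surface in $M$ contains a non-empty $C^2$-open set of embedded symplectic surfaces whose mean curvature flows have planar singularities. In particular these flows exist only for a finite time.
\end{theorem}

Both this theorem and the next use the same long \emph{funnel} $N_L$, depending on a large parameter $L$. It is a graph $\{x=h(|y|),\ z=0\}$ over the $y$-plane, where $0\leq h'\leq10L$, the function $h$ is constant on $[0,1/2]$ and on $[2,\infty)$, and
$$
h(r)=10L(r-1)\qquad\text{for } 7/10\leq r\leq 11/10 .
$$
Thus $N_L$ contains the slowly widening tube
\begin{equation}\label{eq:tube}
|y|=1+\frac{x}{10L},\qquad z=0,\qquad -3L\leq x\leq L,
\end{equation}
which is capped at the narrow end and opens out to a plane at the wide end. We round off the two ends so that $A$ and its derivatives are bounded independently of $L$. On the funnel $\eta=(1+h'^2)^{-1/2}\geq 1/(11L)$. We call the circle $\{x=0\}$ on the tube its \emph{waist}.

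\begin{lemma}
\label{lem:long}
Let $S_L$ be models with $|A|$ bounded independently of $L$. Suppose that in each fixed ball $S_L$ consists, for large $L$, of the tube \eqref{eq:tube} and possibly a second sheet, which converges smoothly to the plane $\{y=1\}$ as $L\to\infty$. Suppose also that $S_L$ contains a path $\sigma$ which crosses the waist exactly once, transversally, and whose endpoints are flat points outside $B_{10}$. Then for all sufficiently large $L$, flows near $S_L$ have $T\leq1$.
\end{lemma}

\begin{proof}
By the maximum principle for $|A|^2$ there is $t_0\in(0,1/2)$, independent of $L$, such that flows near $S_L$ exist on $[0,t_0]$ with uniformly bounded curvature.

If the lemma fails, we can choose a sequence of flows with $T>1$ for which $L\to\infty$, while $\lambda$ and the distance of the initial immersion from $\Sigma_\lambda$ tend to zero as fast as we please. Points move a bounded distance during $[0,t_0]$, so in a fixed ball we see only the evolutions of the tube and of the second sheet. Taken separately, these subconverge to complete flows of bounded curvature, starting from the unit cylinder and from the plane $\{y=1\}$. Such flows are unique \cite{CY}, so they are the shrinking cylinder and the static plane.

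Far along the sequence, therefore, the hypotheses of Theorem \ref{thm:neck} hold. Moreover $F_{t_0}$ is transverse to $D$, and $F_{t_0}^{-1}(D)$ is a single circle close to the waist. Hence $F_{t_0}\circ\sigma$ has odd intersection number with $D$. The endpoints of $\sigma$ stay away from $D$ by \eqref{eq:pseudo}, and this contradicts Corollary \ref{cor:neck}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:symp}]
The complex line $\{y=0\}$ runs down the middle of the funnel, and meets it only at the centre of the cap. We push this line towards the wall of the tube. Let $\chi:\ [0,\infty)\to[0,1]$ be smooth, equal to $1$ near $0$ and supported in $[0,1)$, and define
$$
P_L=\left\{y=\left(1-\frac1L\right)\left(1+\frac{x}{10L}\right)\chi\left(\frac{|w|}{L}\right)\right\}.
$$
This is a graph over the $w$-plane on which $y_2=0$, so $\omega_0$ restricts to $dx\wedge dz$ and $P_L$ is symplectic. Its curvature tends to zero as $L\to\infty$, and it converges on compact sets to $\{y=1\}$.

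For $|x|\leq L$ we have $|y|<1+x/(10L)$ on $P_L$, and for other values of $x$ we have $y=0$. So $P_L$ still meets $N_L$ only at the centre of the cap. In the ball of radius $1/4$ about that point, $P_L\cup N_L$ is a translate of $\{wy=0\}$. Let $S_L$ be the smoothing of $P_L\cup N_L$ in this ball, with choices independent of $L$. Then $S_L$ is an embedded symplectic model, with curvature bounded independently of $L$.

For $\sigma$ we take a path which starts at a distant point of $N_L$, runs down the tube to the cap, passes through the smoothed node, and ends at a distant point of $P_L$. All the hypotheses of Lemma \ref{lem:long} hold, so we can fix $L$ such that flows near $S_L$ have $T\leq1$. The function $\eta$ has a positive lower bound on $S_L$, so Theorem \ref{thm:angle}(2) applies with $t_1=0$ and some $\delta>0$. By Corollary \ref{cor:planar}, flows near $S_L$ have planar singularities.

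It remains to place the model in $M$. By hypothesis the given class contains the smoothing of a surface which is $\{wy=0\}$ in a Darboux chart. Every linear symplectic map agrees near the origin with a Hamiltonian diffeomorphism supported in the chart, so after a Hamiltonian isotopy and a linear change of chart we may assume that $g$ is Euclidean at the origin. Inserting $S_L$ gives embedded symplectic surfaces $\Sigma_\lambda$.

To identify their class, first scale the height of the graph $P_L$ down to zero. Then deform $h$ linearly to the constant $h(2)$, carrying the smoothed node along by translation in the $x$ direction. This is a compactly supported isotopy through embedded symplectic surfaces, and it ends at a smoothing of the original node. Thus $\Sigma_\lambda$, and every surface close to it, lies in the given class.
\end{proof}

\section{Stable type II singularities in every isotopy class}
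\label{sec:main}

The model of Section \ref{sec:symp} has two ends, so it can be inserted only at a node. To treat an arbitrary surface we need a model with one end. It will not be symplectic at first, but will become so before its neck collapses.

\begin{theorem}
\label{thm:main}
Let $M$ be $\RR^4$ or any closed Riemannian four-manifold. Every closed embedded surface in $M$ can be moved, by an isotopy supported in an arbitrarily small ball, into a $C^2$-open set of embedded surfaces whose mean curvature flows have planar singularities.
\end{theorem}

\begin{proof}
We start with an immersed symplectic model, obtained by enlarging the cross-sections of the funnel on the narrow side of the waist without changing their signed areas. For $s\in[-3,1]$ let $r(s)=1+s/10$, and consider the plane curves
$$
\gamma(s,\theta)=\left(\Lambda\cos\theta,\ \left(\frac{r^2}{\Lambda}+\mu\left(\cos^2\theta-\frac14\right)\right)\sin\theta\right).
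$$
Here $\Lambda(s)>0$ and $\mu(s)\geq0$ are smooth, with $\Lambda=r$ and $\mu=0$ outside $(-5/2,-3/2)$, and with $\Lambda=\mu=\Lambda_0$ near $s=-2$, for a large constant $\Lambda_0$ to be fixed below. Each curve is immersed, since the first component of $\gamma_\theta$ vanishes only at $\theta=0,\pi$, where the second is $\pm(r^2/\Lambda+3\mu/4)$.

Because $\int_0^{2\pi}(\cos^2\theta-\frac14)\sin^2\theta\,d\theta=0$, the signed area enclosed by $\gamma(s,\cdot)$ is $\pi r^2$. Differentiating in $s$ shows that $\det(\gamma_s,\gamma_\theta)$ has mean value $rr'$ in $\theta$. There is therefore a smooth periodic function $\zeta(s,\theta)$, of mean zero in $\theta$, with
$$
\zeta_\theta=rr'-\det(\gamma_s,\gamma_\theta).
$$
It vanishes for $s$ outside $(-5/2,-3/2)$. Let $S_L^0$ be obtained from $N_L$ by replacing the tube \eqref{eq:tube} with
\begin{equation}\label{eq:bulb}
x=Ls,\qquad z=\zeta(s,\theta)/L,\qquad y=\gamma(s,\theta).
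\end{equation}
The pull-back of $\omega_0$ is $(\zeta_\theta+\det(\gamma_s,\gamma_\theta))\,ds\wedge d\theta=rr'\,ds\wedge d\theta$, while the area element is of order $L$. Hence there is $c_0>0$, independent of $L$, such that
\begin{equation}\label{eq:margin}
\eta\geq 8c_0/L\qquad\text{on }S^0_L .
\end{equation}
The curvature of $S_L^0$ and its derivatives are bounded independently of $L$.

As $\Lambda_0\to\infty$, the curve $\gamma(-2,\cdot)/\Lambda_0$ converges to $(\cos\theta,(\cos^2\theta-\frac14)\sin\theta)$, for which $\theta=0$ is a regular point and not a crossing. We can therefore fix $\Lambda_0$ so that the point $(s,\theta)=(-2,0)$ is flat for all large $L$.

Next we remove the self-intersections. Two points of \eqref{eq:bulb} have the same $x$ and $y$ only if they are $(s,\theta)$ and $(s,-\theta)$, with $(s,\theta)$ in
$$
Z=\left\{(s,\theta):\ 0<\theta<\pi,\ \frac{r^2}{\Lambda}+\mu\left(\cos^2\theta-\frac14\right)=0\right\}.
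$$
This is a compact subset of $(-5/2,-3/2)\times(0,\pi)$ with at most two points for each $s$. By compactness, the $s$-slices of small neighbourhoods of $Z$ have uniformly small measure. Given $\kappa>0$ we can thus choose a smooth function $b\geq0$, supported in that rectangle, with
\begin{equation}\label{eq:bump}
b>2\sup|\zeta|\quad\text{on }Z,\qquad\qquad \sup_s\int b(s,\theta)\,d\theta\leq\kappa .
\end{equation}
Define $S_L$ in the same way as $S_L^0$, with $\zeta+b$ in place of $\zeta$. Then $z(s,\theta)>z(s,-\theta)$ on $Z$, so $S_L$ is embedded.

The surface $S_L$ is also isotopic to a plane by a compactly supported isotopy. Indeed the inequality on $Z$ is preserved if we deform $z$ linearly to $\beta(s)\sin\theta$, where $\beta\geq0$ is supported in $(-3,-1)$ and positive on $[-5/2,-3/2]$. We can then deform $(\Lambda,\mu)$ linearly to $(r,0)$, let $\beta$ decrease to zero, and flatten the funnel, all through embedded surfaces.

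For fixed $b$, the distance from $S_L$ to $S_L^0$ is $O(1/L)$ in every $C^k$. Lemma \ref{lem:long} therefore applies to $S_L$, with $\sigma$ running along $\theta=0$ from a distant point of the planar end to the point $s=-2$. So for large $L$, flows near $S_L$ have $T\leq1$.

We now show that $\eta$ becomes positive before the singular time. Let $F^0$ and $F$ be the flows of the surfaces obtained by inserting $S_L^0$ and $S_L$, with the same small $\lambda$. There is $t_1\in(0,1/2)$, independent of $b$ and $L$, such that both exist on $[0,t_1]$ once $L$ is large. On this interval $F^0$ has uniformly bounded geometry as an immersion. Continuous dependence on initial data allows us to write $F_t$ as the graph of a normal field $U$ over $F^0_t$, with $\|U\|_{C^2}\leq C_b/L$. Here $C_b$ denotes constants which may depend on $b$, and $C$ will denote constants which do not; neither depends on $L$.

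Linearizing \eqref{eq:mcf} about $F^0$ gives
$$
\nabla_t^\perp U=\Delta^\perp U+\mathcal BU+Q,\qquad |\mathcal B|\leq C,\qquad |Q|\leq C_b/L^2,
$$
where $\mathcal B$ is formed from $A$ and the ambient curvature. In particular $\heat|U|\leq C|U|+C_b/L^2$ weakly. By \eqref{eq:bump}, the integral of $|U(\cdot,0)|$ over any intrinsic unit ball is at most $C\kappa/L+C_b/L^2$. The Gaussian upper bound for the heat kernel gives a pointwise bound of the same form on $[t_1/2,t_1]$, and the interior gradient estimate then gives
\begin{equation}\label{eq:close}
\|U(\cdot,t_1)\|_{C^1}\leq\frac{C\kappa}{L}+\frac{C_b}{L^2}.
\end{equation}

Choose a ball $B$ to which Theorem \ref{thm:angle} applies for both models. By \eqref{eq:margin} and that theorem, $\eta\geq 3c_0/L$ on $F^0_{t_1}$ within distance $1$ of $B$. The values of $\eta$ at corresponding points of the two flows differ by at most $C\|U\|_{C^1}$. In view of \eqref{eq:close} we can choose first $\kappa$ small, then $L$ large, and then $\lambda$ small, so that $\eta\geq2c_0/L$ on $F_{t_1}$ within distance $1/2$ of $B$. By continuous dependence, $\eta\geq c_0/L$ in $B$ at time $t_1$ for all flows near $S_L$. These flows have planar singularities by Corollary \ref{cor:planar}.

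Finally, near any point $p$ of an embedded surface in $M$ there is a chart in which the surface is $\{w=0\}$ and $g(p)$ is Euclidean. Inserting $S_L$ there changes the surface by an isotopy whose support shrinks to $p$ as $\lambda\to0$.
\end{proof}

We close by noting the limits of these results. The argument does not determine the number of planes in a tangent flow or their relative position. Theorem \ref{thm:symp} does not cover embedded symplectic spheres of degree one in $\CP^2$, although inserting $S_L^0$ into a line gives an open set of immersed ones with planar singularities. The K\"ahler angle in our examples comes close to $\pi/2$, and both constructions rely on the loss of embeddedness. We do not know whether type II singularities can be stable for flows in codimension two which remain embedded up to the singular time.

\end{document}
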